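# Quantum homogeneous spaces with reductive isotropy subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected complex semisimple group and let $q$ be not a root of unity. We determine all connected reductive subgroups $H$, of arbitrary rank, such that $G/H$ can be quantized over $U_q(\mathfrak g)$ together with its equivariant vector bundles. We show that every such quantization is realized on simple highest weight modules attached to a generalized Belavin–Drinfeld triple.

## 1. Introduction

We classify the quantizations of $G/H$, where $H$ is any connected reductive subgroup of $G$ and $q\in\mathbb C^\times$ is not a root of unity. By a quantization we mean a semisimple module category over the finite-dimensional $U_q(\mathfrak g)$-modules with the branching rules of $H$. It gives, in particular, a $U_q(\mathfrak g)$-module algebra with the multiplicities of $\mathbb C[G/H]$. We assume neither a classical limit nor unitarity.

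There are two results. By Theorem 11.1, every quantization belongs to an explicit family of categories of highest weight modules. By Theorem 11.2, a quantization exists if and only if $H$ has the maximal torus and the roots of a *twisted centralizer*. This is, up to a central torus, the fixed subgroup of a semisimple isometric automorphism of a Levi subgroup. Thus all closed conjugacy classes and all symmetric spaces are quantizable at every such $q$. On the other hand, $Spin(7)/G_2$ is quantizable at none of them. Neither is $SL(N)/H$ for an irreducible $H$ other than $SL(N)$, $SO(N)$ and $Sp(N)$.

Our starting point is the work of Mudrov [M1]. He realized the non-Levi classes of $Sp(2n)$ on quotients of Verma modules, and asked about the module category they generate and its relation to quantum symmetric pairs [L]. For classical groups, that category was shown in [M2] to be semisimple for almost all $q$. Formal quantizations of many spaces $G/H$ are constructed in [DGS, DM, EE, KST], and dynamical twists for generalized Belavin–Drinfeld triples in [ESS].

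Less is known in the converse direction. Poisson homogeneous spaces are classified by Drinfeld and Karolinsky [Dr, Ka]. At numerical $q$, there are classifications for $G=SL(2)$ [EO], for trivial $H$ when $G=SL(3)$ [Oh] or in the unitary setting [NY], and for Levi subgroups of $SL(N)$, due to Hoshino [Ho].

Let us outline the method. Sections 4 and 5 construct the family. We deform the commutator of the Chevalley generators by a term linking two simple roots. Related deformations appear in [ARS, DC, DNTY, Ho].

In Sections 6–9 we study an arbitrary quantization far from the walls of the Weyl chamber of $H$. We first find highest weight lines in it, with the help of the modular operator (cf. [B, NY]). These lines trivialize the multiplicity spaces, in the manner of Kazhdan and Lusztig [KL], and make the associator triangular. The classification of coideal subalgebras [HK] then singles out a Borel subalgebra for which the associator is an inverse Shapovalov form, as the twists of [ESS] suggest. Section 10 extends this identification to a functor on projective modules. In Section 11, positivity of multiplicities forces the walls of $H$ to coincide with the zeros of the Shapovalov determinant.

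We do not treat disconnected $H$, and we do not decide when two members of the family are equivalent.

## 2. Classical homogeneous spaces

Let $T\subset G$ be a maximal torus, $\Pi=\{\alpha_i\}$ the simple roots, and $Q\subset P$ the root and weight lattices. Short roots of each simple factor have $(\alpha,\alpha)=2$.

Let $S\subset T$ be a maximal torus of $H$, and $P_0\subset P$ the lattice of weights trivial on $S$. Fix positive roots of $H$, independently of $\Pi$. If $\lambda\in P$ restricts to a dominant weight of $H$, then $\mathsf H_\lambda$ denotes the corresponding simple module. The Weyl group $W_H$ acts on $P/P_0$ by $w\cdot\lambda=w(\lambda+\rho_H)-\rho_H$. Put $A_H(e^\lambda)=(-1)^w[\mathsf H_{w\cdot\lambda}]$ if $w\cdot\lambda$ is dominant, and $A_H(e^\lambda)=0$ if there is no such $w$. Then $[V\otimes \mathsf H_\lambda]=A_H(e^\lambda\operatorname{ch}V)$.

**Definition 2.1.** The group $H$ is a *twisted centralizer* if $\mathfrak h=[\mathfrak l,\mathfrak l]^\theta\oplus\mathfrak z$. Here $\mathfrak l$ is a Levi subalgebra, $\mathfrak z$ lies in its centre, and $\theta$ is a semisimple automorphism of $[\mathfrak l,\mathfrak l]$ preserving the form induced from $\mathfrak g$. Two subgroups are *equivalent* if, after conjugation, they have the same maximal torus and the same roots.

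Equivalent subgroups have the same branching rules.

We recall the structure of fixed subalgebras [St]. Let $\tau$ be an isometric permutation of $\Gamma\subset\Pi$, and let $\mathfrak t_\Gamma\subset\mathfrak g_\Gamma$ be the Cartan subalgebra of the corresponding semisimple subalgebra. For a $\tau$-orbit $O$ of positive roots of $\mathfrak g_\Gamma$, choose $\alpha_O\in O$ and put
$$\beta_O=\sum_{\alpha\in O}\alpha,\qquad \alpha_O^\vee=2\beta_O/(\alpha_O,\beta_O).$$
Every $\theta$ as above is conjugate to an automorphism $e_i\mapsto\xi_ie_{\tau i}$ of some $\mathfrak g_\Gamma$. Its $|O|$-th power acts on $\mathfrak g_{\alpha_O}$ by $\epsilon_O\xi^{\beta_O}$, where the sign $\epsilon_O$ is independent of $\xi$. The fixed algebra has Cartan subalgebra $\mathfrak t_\Gamma^\tau$. Its positive roots are the restrictions of the $\alpha_O$ with $\epsilon_O\xi^{\beta_O}=1$, and the $\alpha_O^\vee$ are their coroots.

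As a rule, $\alpha_O^\vee$ is primitive in the coroot lattice of $G$. Exceptions occur only in components of type $A_{2n}$ that are reversed by a power of $\tau$. There the restricted roots form the system $BC_n$, and the exceptional ones are the short roots $\varepsilon_i$.

## 3. Quantum group $U_q(\mathfrak g)$ and its module categories

Fix compatible powers $q^r$, $r\in\mathbb Q$. We use the generators $E_i,F_i,K_i$ of $U=U_q(\mathfrak g)$ from [J], and set $\mathsf E_i=K_i^{-1}E_i$ and $\mathsf F_i=(q_i^{-1}-q_i)F_iK_i$. Then
$$\Delta\mathsf E_i=\mathsf E_i\otimes K_i^{-1}+1\otimes\mathsf E_i,\qquad \Delta\mathsf F_i=\mathsf F_i\otimes1+K_i\otimes\mathsf F_i,\qquad[\mathsf E_i,\mathsf F_j]=\delta_{ij}(K_i^{-1}-K_i).$$
Let $U^+$ and $U^-$ be generated by the $\mathsf E_i$ and the $\mathsf F_i$, respectively. On both algebras, $\partial_i$ (respectively $\partial_i'$) is the sum over all deletions of one letter $i$ from a word, with the factor $q^{-(\alpha_i,\beta)}$. Here $\beta$ is the sum of the simple roots to the left (respectively right) of that letter. The $\partial_i$ commute with the $\partial'_j$, and
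$$[A,\mathsf F_j]=(\partial_j'A)K_j^{-1}-K_j\,\partial_jA,\qquad A\in U^+.\tag{3.1}$$

Let $\mathcal C$ be the category of finite-dimensional modules of type 1. Its braiding is $c=\mathrm{flip}\circ q^{-(\mathrm{wt},\mathrm{wt})}R_0$, where $R_0=1+\sum\mathsf E_i\otimes\mathsf F_i+\cdots$ is a series in $U^+\otimes U^-$. The twist of the simple module $V_\mu$ is $q^{-(\mu,\mu+2\rho)}$. We write $v_\mu$ and $v_\mu^*$ for the highest vector and covector. The maps $\mathsf i:V_{\mu+\nu}\rightleftarrows V_\mu\otimes V_\nu:\mathsf r$ are normalized on highest vectors.

**Definition 3.1.** A *quantization* of $G/H$ is a semisimple $\mathcal C$-module category $\mathcal M$ whose simple objects $X_\lambda$ correspond bijectively to the $\mathsf H_\lambda$, such that
$$\dim\operatorname{Hom}(X_\mu,V\otimes X_\lambda)=\dim\operatorname{Hom}_H(\mathsf H_\mu,V\otimes \mathsf H_\lambda).$$

For $f:X\to V\otimes X'$ and $f':X'\to V'\otimes X''$ put $f\cdot f'=(1\otimes f')f$. We omit identity factors when applying morphisms of $\mathcal C$.

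Let $\operatorname{tr}_V:\operatorname{End}(V\otimes X)\to\operatorname{End}(X)$ be the partial quantum trace. For simple $X,Y$, the *modular operator* $\sigma$ on $\operatorname{Hom}(Y,V\otimes X)$ is defined by the equality of scalars
$$g\,\sigma(f)=\operatorname{tr}_V(fg),\qquad g:V\otimes X\to Y.$$
It is invertible, natural in $V$, and satisfies $\sigma(f\cdot f')=\sigma(f)\cdot\sigma(f')$. Its trace, summed over $Y$, is $\dim_qV$. We also view $\sigma$ as an automorphism of $V\otimes X$.

A statement about finitely many objects of $\mathcal C$ holds for *deep* $\lambda$ if it holds once $\langle\lambda,\gamma^\vee\rangle$ is large for all simple roots $\gamma$ of $H$. The bound may depend on these objects. Statements about series in $U^+\otimes U^-$ are understood degree by degree. For deep $\lambda$ we have $V\otimes X_\lambda\simeq\bigoplus_\nu V[\nu]\otimes X_{\lambda+\nu}$.

## 4. Generalized Verma modules $M(\lambda)$

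**Definition 4.1.** A *datum* $\mathfrak d$ consists of:

- a twisted group algebra $\mathcal T=\bigoplus_{\kappa\in P_0}\mathbb Cu_\kappa$;
- an injection $\tau$ from a subset $\Pi_1\subset\Pi$ to $\Pi$, with $\alpha_i-\alpha_{\tau i}\in P_0$;
- nonzero elements $x_i\in\mathcal T$ of weight $\alpha_i-\alpha_{\tau i}$, $i\in\Pi_1$, such that
$$u_\kappa x_i=q^{(\alpha_i+\alpha_{\tau i},\kappa)}x_iu_\kappa,\qquad \kappa\in P_0.\tag{4.1}$$

Applying (4.1) to the pair $x_i,x_k$ in both orders shows that $\tau$ is an isometry. Let $\Gamma$ be the union of its cycles. The product of the $x_i$ over a cycle is a scalar, so $P_0$ is orthogonal to all $\beta_O$. Let $P_\tau\subset P_0$ be generated by the $\alpha_i-\alpha_{\tau i}$, and let $\mathcal T_\tau\subset\mathcal T$ be the corresponding subalgebra. Note that $P_0\cap Q_\Gamma=(1-\tau)Q_\Gamma\subset P_\tau$.

A *$\mathfrak d$-module* is a $P$-graded $\mathcal T_\tau$-module with $\mathcal T_\tau$-linear operators $e_i,f_i$ of weights $\pm\alpha_i$. The $e_i$ satisfy the relations of the $E_i$, the $f_i$ satisfy those of the $\mathsf F_i$, and
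$$e_if_j-q^{-(\alpha_i,\alpha_j)}f_je_i=\delta_{ij}-\delta_{\tau i,j}\,z_i,\qquad z_i=x_iK_iK_{\tau i}.\tag{4.2}$$
Here $K_i$ acts through the grading, and $z_i=0$ for $i\notin\Pi_1$. Condition (4.1) says that $z_i$ commutes with $\mathcal T$. Characters and highest weights are taken modulo $P_\tau$. If $N$ is a $\mathfrak d$-module and $V\in\mathcal C$, then $V\otimes N$ is a $\mathfrak d$-module via
$$e_i\mapsto E_i\otimes1+K_i\otimes e_i,\qquad f_i\mapsto\mathsf F_i\otimes1+K_i\otimes f_i.$$

The Verma module is $M(\lambda)=(U^-\otimes\mathcal T_\tau)v$. Put $z_i(\lambda)=q^{(\alpha_i+\alpha_{\tau i},\lambda)}x_i$. Then
$$e_i(yv)=(\partial_iy)v-K_i(\partial'_{\tau i}y)K_i^{-1}z_i(\lambda)v,\tag{4.3}$$
where the conjugation acts on $U^-$ only. Commuting $f_j$ through a word in the $e_i$ produces only the operations $\partial,\partial'$ on that word, and these respect the Serre relations. Hence the Serre elements in the $e_i$ $q$-commute with all $f_j$, and so they vanish on $M(\lambda)$.

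Define the Shapovalov form by letting $S_\lambda(\mathsf E_{i_1}\cdots\mathsf E_{i_n},y)v$ be the component of $(-1)^ne_{i_n}\cdots e_{i_1}yv$ in $\mathcal T_\tau v$. The same commutation gives
$$S_\lambda(A,\mathsf F_jy)=-S_\lambda(\partial_jA,y)+S_\lambda\bigl(K_j^{-1}(\partial_k'A)K_j,y\bigr)z_k(\lambda),\tag{4.4}$$
where the last term is present only if $j=\tau k$.

For $\tau=\mathrm{id}$ and $P_0=0$ these are ordinary Verma modules, with the highest weight shifted by $\lambda_0$, where $q^{2(\lambda_0,\alpha_i)}=x_i$. This is the setting of [M1].

Let $m$ be the order of $\tau$ on $\Gamma$, and put $\hat\beta=\sum_{t<m}\tau^t\beta$.

**Lemma 4.2.** There is a character $\chi$ of $Q_\Gamma^\tau$ with the following properties. For each cycle $O\subset\Gamma$, the value $\chi(\beta_O)$ equals $\prod_{i\in O}x_i$ up to a power of $q$. Every singular vector of $M(\lambda)$ has weight $\lambda-\beta$ with $\beta\in Q_\Gamma^+$ and
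$$\chi(\hat\beta)\,q^{(2\lambda-\beta,\hat\beta)}=1.\tag{4.5}$$

*Proof.* Let $yv$ be singular, and put $\langle i_1\dots i_n\rangle=(\partial_{i_n}\cdots\partial_{i_1}y)v$, projected to $\mathcal T_\tau v$. These elements determine $y$. By (4.3),
$$\langle i_1i_2\dots i_n\rangle=q^{-(\alpha_{i_1},\alpha_{i_2}+\dots+\alpha_{i_n})}z_{i_1}\langle i_2\dots i_n,\tau i_1\rangle .$$
Iterating, we see that a word with a nonzero value has all its letters in $\Gamma$.

By (4.1), $q^{-(\alpha_{\tau i},\alpha_k)}z_iz_k$ is symmetric in $i,k$. Therefore $n$ iterations give a factor $\zeta_\beta$ depending only on the weight $\beta$ of the word, and
$$\zeta_{\beta+\gamma}=q^{-(\beta+\tau\beta,\gamma)}\zeta_\beta\zeta_\gamma.$$
For $\tau$-invariant $\gamma$, the element $q^{(\gamma,\gamma)}\zeta_\gamma$ is thus multiplicative. Write it as $\chi(\gamma)K_\gamma^2$. After $mn$ iterations we obtain
$$1=\zeta_\beta\zeta_{\tau\beta}\cdots\zeta_{\tau^{m-1}\beta}=q^{(m-1)(\beta,\hat\beta)}\zeta_{\hat\beta},$$
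which is (4.5). ∎

Let $p$ be Kostant's partition function of $\mathfrak g$, pushed forward to $P/P_\tau$.

**Proposition 4.3.** Up to a nonzero factor, the determinant of $S_\lambda$ in weight $\lambda-\nu$ is
$$\prod_O\prod_{n\ge1}\Bigl(1-\epsilon_O\chi(\beta_O)q^{(2\lambda-n\alpha_O,\beta_O)}\Bigr)^{p(\nu-n\alpha_O)},$$
where $O$ runs over the $\tau$-orbits of positive roots of $\mathfrak g_\Gamma$.

*Proof.* We follow the method of [KK]. Treat $q$ as a variable, and rescale the $x_i$ by variables $\xi_i$. This is legitimate because the commutators in $\mathcal T_\tau$ are powers of $q$. Work over $\mathbb C[q^{\pm1}]$ with the $q$-integers inverted. Take for $U^-$ the graded dual of the algebra generated by the $E_i$, via $\partial_{i_n}\cdots\partial_{i_1}$. The determinant is then a polynomial in $\xi$ with invertible constant term.

By Lemma 4.2, its irreducible factors have the form $1-\zeta\chi(\gamma)q^{(2\lambda-\beta,\gamma)}$. Here $\zeta$ is a root of unity, $\gamma\in Q_\Gamma^\tau$ is primitive, and $\hat\beta$ is a positive multiple of $\gamma$.

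At a generic zero of such a factor, (4.5) has exactly one nonzero solution $\beta$ modulo $P_\tau$. It has none when $\lambda$ is replaced by $\lambda-\beta$. So $M(\lambda-\beta)$ is simple, and therefore cofree over the $e_i$. Singular vectors of a quotient of $M(\lambda)$ by copies of $M(\lambda-\beta)$ consequently lift to $M(\lambda)$. It follows that the radical of $M(\lambda)$ is a direct sum of such copies. By the Jantzen filtration, the exponent of the factor is $k_{\beta,\zeta}\,p(\nu-\beta)$, with $k_{\beta,\zeta}$ independent of $\nu$.

The functions $p(\nu-\beta)$ are linearly independent, so the numbers $k_{\beta,\zeta}$ can be read off at $q=1$. There $U^-$ becomes the ring of functions on the maximal unipotent subgroup, and $\partial,\partial'$ become the two invariant derivatives. By (4.3), $S_\lambda$ is the pull-back along the Lang map of the endomorphism $\theta:e_i\mapsto\xi_ie_{\tau i}$ of $\mathfrak n$. A graded endomorphism of a polynomial ring has the same determinants as its linear part, which here is $1-\theta$. The result is
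$$\prod_{O,n}(1-\epsilon_O\xi^{\beta_O})^{p(\nu-n\alpha_O)},$$
as required. ∎

Call $O$ *resonant* if $\epsilon_O\chi(\beta_O)q^{(2\lambda-n\alpha_O,\beta_O)}=1$ for some integer $n=n_O(\lambda)$. This property does not depend on $\lambda\in P$.

Choose a homomorphism $\log:\mathbb C^\times\to\mathbb Q$ with $\log q=1$. Write $\chi(\gamma)=\xi^\gamma q^{2(\rho_{\mathfrak d},\gamma)}$ with $\log\xi_i=0$, and let $\theta$ be the automorphism $e_i\mapsto\xi_ie_{\tau i}$ of $\mathfrak g_\Gamma$. The resonant orbits then give the positive roots of the root system
$$R_{\mathfrak d}=\{\text{roots }\gamma\text{ of }\mathfrak g_\Gamma^\theta:\ \langle\rho_{\mathfrak d},\gamma^\vee\rangle\in\mathbb Z\},\qquad n_O(\lambda)=\langle\lambda+\rho_{\mathfrak d},\alpha_O^\vee\rangle.\tag{4.6}$$
Its Weyl group $W_{\mathfrak d}$ acts on $P/P_\tau$ and on $P/P_0$ by $s_O\cdot\lambda=\lambda-n_O(\lambda)\alpha_O$. The linear part of this action comes from the Weyl group of $G$. We call $\lambda$ *$\mathfrak d$-dominant* if $n_O(\lambda)>0$ for all resonant $O$.

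Let $L(\lambda)$ be the simple quotient of $M(\lambda)$. Let $\mathcal O$ be the category of $\mathfrak d$-modules of finite length with such composition factors. Proposition 4.3 gives the Jantzen sum formula
$$\sum_{k>0}\operatorname{ch}M(\lambda)^k=\sum_{n_O(\lambda)>0}\operatorname{ch}M(s_O\cdot\lambda).$$
Its usual consequences follow by the arguments of [KK] and [Hu, Ch. 3, 5]:

- $L(\mu)$ occurs in $M(\lambda)$ if and only if $\mu$ is reached from $\lambda$ by a descending chain of reflections.
- $\mathcal O$ is stable under $\mathcal C$ and decomposes according to $W_{\mathfrak d}$-orbits.
- A projective cover $\mathbb P(\mu)$ of $L(\mu)$ with a Verma flag contains $M(\nu)$ with multiplicity $[M(\nu):L(\mu)]$.
- For $\mathfrak d$-dominant $\mu$, the module $M(\mu)$ is projective, and
$$\dim\operatorname{Hom}(M(\mu),V\otimes M(\lambda))=\sum_{\kappa\in P_\tau}\dim V[\mu-\lambda+\kappa].\tag{4.7}$$

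## 5. Simple modules $L(\lambda)$ of dominant weight

**Proposition 5.1.** If $\lambda$ is $\mathfrak d$-dominant, then
$$\operatorname{ch}L(\lambda)=\sum_{w\in W_{\mathfrak d}}(-1)^w\operatorname{ch}M(w\cdot\lambda).$$
For every $V\in\mathcal C$, the module $V\otimes L(\lambda)$ is a direct sum of modules $L(\mu)$ with $\mathfrak d$-dominant $\mu$.

*Proof.* In this proof, dominant means $\mathfrak d$-dominant. Write $\operatorname{ch}L(\lambda)=\sum m_w(\lambda)\operatorname{ch}M(w\cdot\lambda)$. Fix a simple reflection $s=s_O$ of $W_{\mathfrak d}$. Let $\lambda$ be dominant and far from all the other walls. Let $V$ be the sum of the adjoint and the fundamental modules, and let $N$ be the number of positive roots of $\mathfrak g$.

*Step 1: $V\otimes L(\lambda)$ is a sum of dominant simple modules.* Suppose $L(\mu)$ is a submodule or a quotient of $V\otimes L(\lambda)$. The leading term of a singular vector shows that $\mu-\lambda$ is a weight of $V$.

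If $\mu$ is not dominant, then $n_O(\lambda)$ is bounded. The modules $M(\mu)$ and $M(s\cdot\lambda)$ then have no singular vectors down to a large depth $n$. The part of $L(\mu)$ of depth at most $n$ has dimension of order $n^N$. That of $V\otimes L(\lambda)$ is $O(n^{N-1})$, because $\operatorname{ch}L(\lambda)\le\operatorname{ch}M(\lambda)-\operatorname{ch}L(s\cdot\lambda)$. This contradiction shows that $\mu$ is dominant.

Hence a nonzero image of a dominant $M(\mu)$ in $V\otimes L(\lambda)$ has dominant socle, and so it is simple. By projectivity, the sum of these images contains all dominant composition factors. The quotient by this sum has no simple quotient, so it is zero.

*Step 2: $m_w=(-1)^w$ far from the walls.* Compare the coefficients of $\operatorname{ch}M(w\cdot(\lambda+\nu))$ in the decomposition of Step 1. This gives $m_w(\lambda+\nu)=m_w(\lambda)$ for a weight $\nu$ of $V$ with maximal $\langle\nu,\alpha_O^\vee\rangle$. It gives the same for every weight $\nu$ when $\lambda$ is also far from the wall of $s$. So $m_w$ is constant on the set of $\lambda$ under consideration.

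Put $\Theta(\mu)=\sum m_we^{w\cdot\mu}$ for all $\mu$. Choose $\lambda$ and a weight $\nu$ of $V$ such that $\mu=\lambda+\nu$ is not dominant. By Step 1, $\Theta(\mu)$ is zero if $s\cdot\mu=\mu$, and is proportional to $\Theta(s\cdot\mu)$ otherwise. Since $m_1=1$ and $m_s<0$, both cases give $m_{ws}=-m_w$. This holds for every $s$, so $m_w=(-1)^w$.

*Step 3: all dominant weights.* Let $\lambda$ be far from all walls, and let $V'\in\mathcal C$ be arbitrary. The numerator of $\operatorname{ch}(V'\otimes L(\lambda))$ vanishes at the identity to order $|R_{\mathfrak d}^+|$. Characters have nonnegative coefficients, so the same holds for each composition factor $L(\mu)$.

Its numerator is thus a function on a $W_{\mathfrak d}$-orbit that annihilates all polynomials of degree less than $|R_{\mathfrak d}^+|$. The top degree of the coinvariant algebra is spanned by the product of the coroots. Hence the orbit is regular and the function is alternating. So $\mu$ is dominant and the character formula holds for it.

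Every dominant $\mu$ arises in this way. Indeed, $\mathbb Z[P]$ is finite over the character ring of $G$, so it is generated over that ring by the $e^\lambda$ with $\lambda$ far from the walls. Finally, dominant simple modules have no extensions, by projectivity of the $M(\mu)$. ∎

Let $\mathcal O^+(\mathfrak d)$ be the category of finite sums of the modules $\mathcal T\otimes_{\mathcal T_\tau}L(\lambda)$ with $\mathfrak d$-dominant $\lambda$, and $\mathcal T$-linear maps. It is a semisimple $\mathcal C$-module category. Its simple objects are indexed by the $\mathfrak d$-dominant elements of $P/P_0$.

**Definition 5.2.** The datum is *adapted* to $H$ if $W_{\mathfrak d}$ and $W_H$ coincide as groups of affine transformations of $P/P_0$ and have the same dominant weights.

For an adapted datum, Proposition 5.1 shows that $\mathcal O^+(\mathfrak d)$ is a quantization of $G/H$.

## 6. Highest weight lines

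From now on, $\mathcal M$ is an arbitrary quantization. By Kronecker's theorem, we can fix an absolute value on $\mathbb C$, possibly non-archimedean, with $|q|>1$. Put $\deg t=\log|t|/\log|q^2|$.

**Lemma 6.1.** Let $F$ be a dimension-preserving fibre functor on the modules of $\mathcal C$ with weights in $Q$. Let $\sigma$ be a monoidal automorphism of $F$ with $\operatorname{Tr}\sigma_V=\dim_qV$. Then the maximal degree of an eigenvalue of $\sigma$ on $F(V_\mu)$ is $(\rho,\mu)$, and it is attained exactly once.

*Proof.* Send $V$ to $\sum z^{\deg t}$, the sum over the eigenvalues $t$ of $\sigma_V$. This is a homomorphism from the character ring to the algebraically closed field of Hahn series in $z^{-1}$. It extends to $\mathbb Z[Q]$. Let the image of $e^\nu$ have degree $(\eta,\nu)$, where we may assume $\eta$ dominant.

All eigenvalues on $F(V_\mu)$ have degree at most $(\eta,\mu)$. Since $\dim V_{n\mu}$ grows polynomially, the trace condition gives
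$$(\eta-\rho,\mu)\ge0\quad\text{for all dominant }\mu.\tag{6.1}$$

Suppose that $\mu$ is orthogonal to all simple roots orthogonal to $\eta$. Then the degree $n(\eta,\mu)$ is attained on $F(V_{n\mu})$ exactly $k^n$ times, for some positive integer $k$. Polynomial growth forces $k=1$. The top eigenvalue is then $t_0^n$ for some $t_0$. We claim that $\deg t_0\le(\rho,\mu)$.

In the non-archimedean case this follows from $|t_0|=|\dim_qV_\mu|$. In the archimedean case, consider
$$B(y,z)=\sum_ny^n\sum_t(t/t_0^n)\,z^{\deg(t/t_0^n)},$$
where $t$ runs over the eigenvalues on $F(V_{n\mu})$.

Let $\nu$ run over the extreme weights of $V_\mu$. By Weyl's formula, $\prod_\nu(1-ye^\nu)\sum_ny^n\operatorname{ch}V_{n\mu}$ is a polynomial in $y$. Apply the homomorphism $V\mapsto\sum tz^{\deg t}$ and rescale $y$. Then $\prod_\nu(1-ye^\nu)$ becomes an element $b(y,z)$ such that $bB$ is polynomial in $y$. Hence the coefficient of each power of $z$ in $B$ is rational in $y$.

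The poles of these coefficients at $y=1$ have bounded order, by polynomial growth. The coefficient of $z^0$ is $1/(1-y)$. Extracting the poles of maximal order gives $b(1,z)=0$. At $z=1$ this says that $t_0=q^{2(\rho,\nu)}$ for an extreme weight $\nu$, which proves the claim.

By linearity, $(\eta-\rho,\eta)\le0$. Together with (6.1) this gives $(\eta-\rho,\eta-\rho)\le0$. So $\eta=\rho$, and the preceding argument applies to every $\mu$. ∎

A *system of lines* consists of morphisms $\iota_\mu:X_{\lambda+\mu}\rightleftarrows V_\mu\otimes X_\lambda:\pi_\mu$, for $\mu\in P^+$ and deep $\lambda\in P$, such that
$$\pi_\mu\iota_\mu=1,\qquad\iota_\mu\cdot\iota_\nu=\mathsf i\,\iota_{\mu+\nu},\qquad\pi_\mu(1\otimes\pi_\nu)=\pi_{\mu+\nu}\mathsf r.\tag{6.2}$$
We require $\iota_\mu\pi_\mu$ to commute with $\sigma$. We also require isomorphisms $u_\kappa:X_{\lambda+\kappa}\to X_\lambda$, $\kappa\in P_0$, commuting with all $\iota$ and $\pi$. Each family $u_\kappa$ is unique up to a scalar, so they span a twisted group algebra $\mathcal T$.

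**Proposition 6.2.** For a suitable choice of $\Pi$, a system of lines exists.

*Proof.* Choose $\Pi$ so that a generic $H$-dominant cocharacter of $S$ is dominant. Let $I\subset\Pi$ consist of the roots trivial on $S$. Let $\mathcal C_I$ be the module category of the corresponding quantum Levi subalgebra, with simple objects $V_\mu^I$. For $\mu\in P^+$ and $H$-dominant $\lambda$, the object $X_{\lambda+\mu}$ occurs in $V_\mu\otimes X_\lambda$ with multiplicity $\dim V^I_\mu$.

For $\nu\in\mu+\mu'-Q_I$, we have $\operatorname{Hom}(V_\nu,V_\mu\otimes V_{\mu'})=\operatorname{Hom}(V^I_\nu,V^I_\mu\otimes V^I_{\mu'})$. So these top isotypic components define an action on $\mathcal M$ of the monoidal subcategory of $\mathcal C_I$ spanned by the $V_\mu^I$, $\mu\in P^+$.

Let $\mu_0$ be the sum of the fundamental weights outside $I$. The one-dimensional module $V^I_{\mu_0}$ commutes with all objects via the ordinary flip, and it acts fully faithfully. On the colimit along this functor, the action extends to $\mathcal C_I$. Let $\sigma^I$ be its modular operator.

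Modules with weights in $Q_I$ act on each $X_\lambda$ through a fibre functor, to which Lemma 6.1 applies. Applied to $(V_\mu^I)^*\otimes V_\mu^I$, it shows that $\sigma^I$ has exactly one eigenvalue of top degree on $\operatorname{Hom}(X_{\lambda+\mu},V_\mu\otimes X_\lambda)$. Let $\iota_\mu\pi_\mu$ be its spectral projector.

The product of two top lines is the top line of the tensor product, so it lies in a single constituent. Tensoring with $(V^I_{\mu+\nu})^*$ and using the lemma again shows that this constituent is $V^I_{\mu+\nu}$. The automorphism $\sigma$ preserves partial traces, so it commutes with $\sigma^I$ and with the projectors.

Thus (6.2) holds up to a scalar 2-cocycle on the set of $H$-dominant $\lambda\in P$, ordered by $P^+$. This poset is directed, so its higher cohomology vanishes. Vanishing of $H^2$ gives (6.2), and vanishing of $H^1$ gives the $u_\kappa$. ∎

## 7. The fusion operator

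Fix a system of lines. For $w\in V[\nu]$ and large $\Lambda\in P^+$, let $\phi_w:V_{\Lambda+\nu}\to V\otimes V_\Lambda$ be the morphism with $(1\otimes v_\Lambda^*)\phi_w(v_{\Lambda+\nu})=w$. For $t\in\mathcal T$ put
$$a(w\otimes t)=\bigl((1\otimes\pi_\Lambda)\,\phi_w\,\iota_{\Lambda+\nu}\bigr)\cdot t.$$
Let $\iota^\vee_\Lambda:X_\mu\to V_\Lambda^*\otimes X_{\mu+\Lambda}$ be adjoint to $\pi_\Lambda$.

**Lemma 7.1.** For deep $\lambda$, the map $a:(V\otimes\mathcal T)[\mu-\lambda]\to\operatorname{Hom}(X_\mu,V\otimes X_\lambda)$ is bijective and independent of $\Lambda$. The target is spanned by the images of the $\iota^\vee_\Lambda\cdot\iota_{\Lambda+\nu}\cdot u_\kappa$ under morphisms of $\mathcal C$.

*Proof.* For $\psi:V_{\Lambda'}\otimes V\to V_{\Lambda'+\nu'}$, consider the functional $f\mapsto\pi_{\Lambda'+\nu'}\psi(\iota_{\Lambda'}\cdot f)$. By (6.2), its value on $a(w)$ is given by the morphism
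$$\mathsf r(\psi\otimes1)(1\otimes\phi_w)\mathsf i:V_{\Lambda'+\Lambda+\nu}\to V_{\Lambda'+\Lambda+\nu'}.$$
This is zero for $\nu\ne\nu'$, and it is the scalar $v^*_{\Lambda'+\nu}\psi(v_{\Lambda'}\otimes w)$ for $\nu=\nu'$. For large $\Lambda'$, these scalars give all linear functions of $w$, and they do not involve $\Lambda$. So $a$ is injective. It is bijective by a dimension count, and hence independent of $\Lambda$.

Now let $\psi:V_{\Lambda+\nu}\to V_\Lambda\otimes V$, and let $b$ be the image of $\iota^\vee_\Lambda\cdot\iota_{\Lambda+\nu}$ under its adjoint. For $g:V\otimes X_\lambda\to X_\mu$, we have $gb=\operatorname{tr}_{V_\Lambda}\bigl((1\otimes g)\psi\iota_{\Lambda+\nu}\pi_\Lambda\bigr)$. Since $\sigma$ commutes with $\iota\pi$, this is a nonzero multiple of $\pi_\Lambda(1\otimes g)\psi\iota_{\Lambda+\nu}$. The first computation, with the arrows reversed, shows that these functionals separate the morphisms $g$. ∎

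Define the *fusion operator* by
$$a(w)\cdot a(w')=a\bigl(J(\lambda)(w\otimes w')\bigr),$$
where $X_\lambda$ is the *middle* object of the product. It has coefficients in $\mathcal T$ and total weight zero, and $J(\lambda+\kappa)=u_\kappa J(\lambda)u_\kappa^{-1}$. On vectors whose second factor has weight $\lambda'-\lambda$, associativity reads
$$(\Delta\otimes1)J(\lambda)\;J(\lambda')_{12}=(1\otimes\Delta)J(\lambda')\;J(\lambda)_{23}.\tag{7.1}$$
On both sides, the $\mathcal T$-coefficients of $J(\lambda')$ stand to the left of those of $J(\lambda)$.

**Lemma 7.2.** The difference $J(\lambda)-1$ is a series in $U^+\otimes U^-\otimes\mathcal T$, with both legs of positive length.

*Proof.* The definition of $a$ and (6.2) give
$$\iota_\mu\cdot a(w)=a(v_\mu\otimes w),\qquad(1\otimes\pi_\mu)a(y)=a\bigl((1\otimes v_\mu^*)y\bigr).\tag{7.2}$$
By the first identity, a homogeneous first leg $\xi$ of $J$ is a natural operator with $\xi(v_\mu\otimes w)=v_\mu\otimes\xi w$. Elements of $U^+$ have the same property.

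On the lowest vector $v'$ of $V_\Lambda^*$, with $\Lambda$ large, $\xi$ agrees with a unique $A\in U^+$. It therefore agrees with $A$ on $v_\mu\otimes v'$. Every weight vector is the image of such a vector under a morphism, so $\xi=A$.

The second identity treats the second leg dually. Finally, $J=1$ when either module is trivial. ∎

The eigenvalues of $\sigma$ on the $\iota_\mu$ are multiplicative. So they equal $d(\lambda+\mu)/d(\lambda)$ for a nowhere vanishing function $d$ of deep $\lambda$. By the definition of $a$, the operator $\sigma$ acts on $a(V[\nu])\subset\operatorname{Hom}(X_{\lambda+\nu},V\otimes X_\lambda)$ by $d(\lambda+\nu)/d(\lambda)$. Hence
$$\sum_\nu\dim V[\nu]\,d(\lambda+\nu)=\dim_qV\cdot d(\lambda).$$
Since $q^{2\rho}$ has trivial stabilizer in the Weyl group, the solutions of this system are
$$d(\lambda)=\sum_{\mathfrak c}k_{\mathfrak c}\,q^{-2(\rho_{\mathfrak c},\lambda)}.$$
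Here $\mathfrak c$ runs over the Weyl chambers of $G$, and $\rho_{\mathfrak c}$ is the corresponding conjugate of $\rho$.

For $\kappa\in P_0$, the ratio $d(\lambda+\kappa)/d(\lambda)$ is independent of $\lambda$. Let $P_1\subset P_0$ be the kernel of this character. Then $k_{\mathfrak c}\neq0$ implies $\rho_{\mathfrak c}\perp P_1$. Since $\sigma$ is multiplicative, $J$ involves only the $u_\kappa$ with $\kappa\in P_1$.

Consequently, every regular real vector $h\perp P_1$ grades the multiplicity spaces, compatibly with products. The components of top degree form a system of lines for the chamber of $h$, with the same $\mathcal T$ and $d$. Explicitly, the new $\iota_\mu$ is the image under $a$ of the extreme vector of weight $\mu$, obtained from the highest vector by divided powers. Identities (6.2) hold because $J$ fixes tensor products of these vectors. Lemmas 7.1 and 7.2 therefore apply to every such chamber.

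## 8. Choice of the Weyl chamber

Fix a sequence $\lambda_n$ receding from all walls of $H$, and a nonprincipal ultrafilter. The ultraproducts of the spaces $\operatorname{Hom}(X_{\lambda_n+\mu},V\otimes X_{\lambda_n+\lambda})$ define a module category $\mathcal M_\infty$ over the ultrapower of $\mathbb C$. In it, the results of Section 7 hold for *all* $\lambda\in P$.

Call a subfunctor $Y$ of $V\otimes-$ on $\mathcal M_\infty$ *stable* if
$$c_{V',V}^{-1}\bigl(Y(V'\otimes X)\bigr)\subset V'\otimes Y(X)\quad\text{for all }V',X.\tag{8.1}$$

**Lemma 8.1.** Use the system of lines of any chamber from Section 7. A stable subfunctor is spanned by $a(Y\otimes\mathcal T)$ for a $P$-graded subspace $Y\subset V$ independent of $\lambda$. This subspace is preserved by the first legs of $J$ and by the second legs of $R_0J$. The subspace $Y\otimes V'$ is again stable.

*Proof.* Let $\ell(\lambda)$ be the length of $Y(X_\lambda)$. By (8.1), $\sum_\nu\dim V'[\nu]\,\ell(\lambda+\nu)\le\dim V'\cdot\ell(\lambda)$. Considering a minimum of $\ell$ shows that $\ell$ is constant. So (8.1) is an equality.

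Let $Y_\lambda\subset V\otimes\mathcal T$ correspond to $Y(X_\lambda)$. By (7.2), the operation $f\mapsto(1\otimes\pi_\mu)c(\iota_\mu\cdot f)$ acts on $a(V[\nu])$ by $q^{-(\mu,\nu)}$. Hence $Y_{\lambda+\mu}=K_\mu^{-1}Y_\lambda$ for all $\mu\in P$.

For $\kappa\in P_0$, the space $Y_\lambda$ is therefore preserved by $K_\kappa\otimes\operatorname{Ad}u_\kappa$. In a fixed total weight, these operators separate any two weights $\nu\ne\nu'$ of $V$. Indeed, for $\kappa=\nu-\nu'$ the ratio of the eigenvalues is $q^{(\kappa,\kappa)}\ne1$. Thus $Y_\lambda=Y\otimes\mathcal T$ with $Y$ graded.

The subspace $Z\subset V\otimes V'\otimes\mathcal T$ corresponding to $Y(V'\otimes X_\lambda)$ has two descriptions: $J(Y\otimes V')$ and $cJ(V'\otimes Y)$. The first differs from $Y\otimes V'$ by terms that lower the height in $V'$. The second differs from it by terms that raise that height. Counting the dimensions of the intersections of $Z$ with the two height filtrations shows that $Z$ is graded by this height. So $Z=Y\otimes V'\otimes\mathcal T$, which gives the assertion about legs. The subfunctor $Y(V'\otimes-)$ is stable by the hexagon identity. ∎

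Fix $\mathfrak c_0$ with $k_{\mathfrak c_0}\ne0$. Let $\Sigma$ be the set of weights $\nu\in\overline{\mathfrak c_0}$ whose line $\iota_\nu$, in the system of $\mathfrak c_0$, is stable. This line is intrinsic. It is the whole eigenspace of $\sigma$ in $\operatorname{Hom}(X_{\lambda+\nu},V\otimes X_\lambda)$ for the eigenvalue $d(\lambda+\nu)/d(\lambda)$, where $V$ is simple with extreme weight $\nu$.

Call a chamber $\mathfrak c$ *good* if $\rho_{\mathfrak c}\perp P_1$ and $\Sigma\subset\overline{\mathfrak c}$. For instance, $\mathfrak c_0$ is good. From now on, $\Pi$, $a$ and $J$ refer to a good chamber. Denote by $\varphi_i(\lambda)\in U^-\otimes\mathcal T$ the coefficient of $\mathsf E_i$ in the first leg of $J(\lambda)$.

**Proposition 8.2.** No $\varphi_i$ vanishes identically on $\mathcal M_\infty$.

*Proof.* We first show that an extreme vector $w\in V_\mu[\nu]$ spanning a stable subspace is highest. By Lemma 8.1,
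$$c\bigl(a(w')\cdot a(w)\bigr)=q^{-(\operatorname{wt}w',\nu)}a(w)\cdot a(w')\quad\text{for all }w'.$$
The partial trace of $c_{V_\mu,V_\mu}$ is the twist. In its diagonal entry at $a(w)$, only $w'=w$ contributes. So
$$q^{-(\nu,\nu)}\,d(\lambda+\nu)/d(\lambda)=q^{-(\mu,\mu+2\rho)}.$$
Since $k_{\mathfrak c_0}\ne0$, this gives $(\rho_{\mathfrak c_0},\nu)=(\rho,\mu)$, that is, $\nu\in\overline{\mathfrak c_0}$. Hence $\nu\in\Sigma$, and $\nu=\mu$ because the chamber is good.

Let $\mathcal H\subset U$, over the ultrapower field, be the algebra of elements that preserve all stable subspaces. It contains the $K_i^{\pm1}$. It is a right coideal, because $Y\otimes V'$ is stable whenever $Y$ is.

We use the following result of Heckenberger and Kolb [HK, §3.1]. For any such subalgebra there are $I\subset\Pi$ and an element $u$, of minimal length in $uW_I$, such that the image of $\mathcal H$ under the Lusztig automorphism $T_{u^{-1}}$ lies between $U_q(\mathfrak l_I)$ and $U_q(\mathfrak p_I^+)$.

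In particular, $\mathcal H$ preserves the line $V_\mu[u\mu]$ for every dominant $\mu\perp I$. By Lemma 8.1, this line is preserved by the first legs of $J$ and the second legs of $R_0J$. So it is stable, and $u\mu=\mu$ by the first paragraph. Therefore $u=1$.

Suppose that $\varphi_i=0$. Then $J(\mathsf F_iv_\rho\otimes w')=\mathsf F_iv_\rho\otimes w'$ for all $w'$. By (7.2),
$$(1\otimes\pi_\rho)\,c^{-1}\bigl(a(\mathsf F_iv_\rho)\cdot a(w')\bigr)=0 .$$
Let $Y$ be the smallest subfunctor such that $V'\otimes Y$ contains the images of all $c^{-1}(a(\mathsf F_iv_\rho)\cdot a(w'))$. It is stable by the hexagon identity, and it is killed by $\pi_\rho$. So it contains $\mathsf F_iv_\rho$ but not $v_\rho$.

Thus $E_i\notin\mathcal H$. It follows that $i\notin I$, and so $F_i\notin\mathcal H$. But $\mathsf F_i=\mathsf F_i+\varphi_i$ is a second leg of $R_0J$, which is a contradiction. ∎

## 9. The fusion operator as an inverse Shapovalov form

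**Proposition 9.1.** There is a datum $\mathfrak d$, with the algebra $\mathcal T$ of Section 6, such that for deep $\lambda$ the form $S_\lambda$ is nondegenerate and $J(\lambda)$ is its canonical element.

*Proof.* Take the coefficient of $\mathsf E_i$ in the first leg of (7.1):
$$\Phi_i(\lambda)(K_i^{-1}\otimes1)+J(\lambda)\bigl(\varphi_i(\lambda')\otimes1\bigr)=\Delta\varphi_i(\lambda')\,J(\lambda),\qquad\Phi_i=(\partial_i'\otimes1)J.\tag{9.1}$$
Put $\Psi_j=(\operatorname{Ad}K_j\otimes1)\bigl((\partial_j\otimes1)J+(1\otimes\mathsf F_j)J\bigr)$. We construct $\tau$ and the $x_k$ so that
$$\Psi_j(\lambda)=z_k(\lambda)\Phi_k(\lambda)\ \text{ if }j=\tau k,\qquad\Psi_j=0\ \text{ if }j\notin\tau\Pi_1.\tag{9.2}$$

First we note what (9.2) implies. Write $J=\sum A_b\otimes B_b\otimes t_b$. Comparing (9.2) with (4.4), induction on the length of $y$ gives
$$\sum_bS_\lambda(A_b,y)\,t_bB_b=y\tag{9.3}$$
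for every $y$ in the algebra generated by those $\mathsf F_j$ for which (9.2) holds. Once (9.2) is known for all $j$, this is the proposition.

We use induction on root length. Let $\Pi'$ be the set of simple roots of a given length, and assume (9.2) for the shorter ones.

*Step 1: $\varphi_i$ is linear for $i\in\Pi'$.* Since $\rho\perp P_1$, the element $\varphi_i$ is a linear combination of the $\mathsf F_j$, $j\in\Pi'$, plus a polynomial in shorter $\mathsf F_j$. Suppose its longest part $y$ has length $n\ge2$.

Put $\lambda'=\lambda$ in (9.1). The resulting identity holds on the zero weight spaces of all objects of $\mathcal C$, hence on the highest vector of the Verma module of $U$ of weight zero. Its terms of length $n-1$ give
$$\sum_jK_j^{-1}(\partial_jy)K_j\otimes\varphi_j=\sum_j\partial_j'y\otimes(\varphi_j+\mathsf F_j).$$
Here $j$ runs over the shorter roots, and the conjugation acts on $U^-$ only.

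By (9.2), $\varphi_j+\mathsf F_j$ equals $z_k\varphi_k$ for $j=\tau k$, and is zero otherwise. In particular, these $\varphi_j$ are linearly independent over $\mathcal T$. Comparing their coefficients and using (4.3), we find that $yv$ is killed by the $e_k$ of all shorter roots. This contradicts (9.3).

*Step 2: the linear relations.* Write $\varphi_i=\sum_{j\in\Pi'}\varphi_{ij}\mathsf F_j$. Put $\tilde\Phi_j=q^{(\alpha_j,\lambda)}\Phi_j$ and $\tilde\Psi_j=q^{-(\alpha_j,\lambda)}\Psi_j$. By (3.1), equation (9.1) becomes
$$\sum_j\bigl(\delta_{ij}+\varphi_{ij}(\lambda')\bigr)q^{-(\alpha_j,\lambda')}\,\tilde\Phi_j(\lambda)=\sum_j\varphi_{ij}(\lambda')q^{(\alpha_j,\lambda')}\,\tilde\Psi_j(\lambda).$$
The rows of coefficients span a graded $\mathcal T$-module $N(\lambda')$ of rank $|\Pi'|$. It consists of relations among the $\tilde\Phi_j(\lambda)$ and $\tilde\Psi_j(\lambda)$.

The parts of $\Phi_j$ and $\Psi_j$ with trivial first leg are $\varphi_j$ and $\varphi_j+\mathsf F_j$. They span a module of rank $|\Pi'|$. So the module of all relations has rank exactly $|\Pi'|$, and it equals $N(\lambda')$. Taking neighbouring $\lambda,\lambda'$ shows that $N=N(\lambda)$ is independent of deep $\lambda$.

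*Step 3: splitting the relations.* Since $J(\lambda+\kappa)=u_\kappa J(\lambda)u_\kappa^{-1}$, the group $P_0$ acts on $N$. It transforms the coefficient $t$ of $\tilde\Phi_j$ into $q^{(\alpha_j,\kappa)}u_\kappa^{-1}tu_\kappa$, and that of $\tilde\Psi_j$ into $q^{-(\alpha_j,\kappa)}u_\kappa^{-1}tu_\kappa$.

In a homogeneous relation, the terms $\tilde\Phi_j$ and $\tilde\Phi_k$ with $j\ne k$ have different characters, as $\kappa=\alpha_j-\alpha_k$ shows. The same is true for $\tilde\Psi_j$ and $\tilde\Psi_k$. Hence $N$ is spanned by eigenvectors, each involving at most one $\tilde\Phi$ and at most one $\tilde\Psi$.

By Proposition 8.2, there is no relation $\tilde\Phi_k=0$. As $N$ has rank $|\Pi'|$, every $j$ satisfies exactly one relation, either $\tilde\Psi_j=0$ or $\tilde\Psi_j=x_k\tilde\Phi_k$ with $x_k\neq0$. Different $j$ give different $k$. Put $\tau k=j$. Equality of the two characters in this relation is (4.1), and the relation itself is (9.2). ∎

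**Proposition 9.2.** No hyperplane $\beta_O^\perp$ with resonant $O$ meets the open Weyl chamber of $H$. The good chamber can be chosen so that deep weights are $\mathfrak d$-dominant.

*Proof.* If such a hyperplane met the chamber, there would be arbitrarily deep $\lambda$ with $n_O(\lambda)\in\{1,2\}$. This contradicts Propositions 4.3 and 9.1.

Fix $\eta\in P$ in the open chamber of $H$, and choose a good chamber that maximizes $(\rho_{\mathfrak c},\eta)$. For $j\in\Gamma$, the second legs $\mathsf F_j+\varphi_j=z_k\varphi_k$ of $R_0J$ span all $\mathsf F_j$, $j\in\Gamma$. By Lemma 8.1, therefore, $\Sigma\perp\Gamma$.

For a cycle $O\subset\Gamma$, let $w_O$ be the longest element of the group generated by its reflections. It fixes $\Sigma$, and it subtracts from $\rho$ a positive multiple of $\beta_O$, which is orthogonal to $P_0$. So $w_O\mathfrak c$ is good. By maximality, $(\beta_O,\eta)\ge0$. The same then holds for all orbits of positive roots. For resonant $O$, the first assertion shows that $\beta_O$ is positive on the whole open chamber of $H$. ∎

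We keep this choice. For deep $\lambda$, the singular vector of $V\otimes M(\lambda)$ with leading term $w$ is $\sum A_bw\otimes B_bt_bv$. The corresponding morphisms multiply by the rule $J(\lambda)$. So the morphisms between deep objects of $\mathcal O$ are identified with morphisms of $\mathcal M$, compatibly with products and with $\mathcal C$. We call this the *deep correspondence*.

## 10. A functor on projective modules

The deep correspondence concerns only modules $V$ that are small compared with the distance to the walls. We now remove this restriction. Let $\Omega\subset P$ be the set of weights at distance at least $N_0$ from the walls of $H$. The large constant $N_0$ is fixed below.

**Proposition 10.1.** There are linear maps
$$\operatorname{Hom}(M(\mu),V\otimes M(\lambda))\to\operatorname{Hom}(X_\mu,V\otimes X_\lambda)$$
for all $\lambda,\mu\in\Omega$ and all $V\in\mathcal C$. They are natural in $V$, preserve identities and products, and commute with the $u_\kappa$.

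*Proof.* Let $h=\eta^\vee+\epsilon\rho$, where $\eta^\vee$ is a strictly $H$-dominant cocharacter of $S$ and $\epsilon>0$ is small. Then $h$ is regular and orthogonal to $P_1$. We have $P_\tau\subset P_1$, because the $x_i$ occur in $J$.

In this proof, $P^+$, $V_\Lambda$, $\iota$ and $\pi$ refer to the chamber of $h$. Then $\Omega+P^+\subset\Omega$, and $\lambda+\Lambda$ becomes arbitrarily deep as $\Lambda$ grows in all directions.

For fundamental $\omega$, the morphisms $\iota_\omega$ and $\pi_\omega$ are defined on $\Omega$ in both categories. The braiding of adjacent factors permutes their products, with the scalars $q^{-(\omega,\omega')}$. So the full twist acts on such a product by its eigenvalue on the Cartan component. This eigenvalue occurs on no other component. Hence the products define $\iota_\Lambda$, $\pi_\Lambda$ and $\iota_\Lambda^\vee$ for all $\Lambda$ on all of $\Omega$, and (6.2) holds. Contracting $\iota^\vee_\Lambda\cdot\iota_\Lambda$ gives a product of eigenvalues of $\sigma$. It is nonzero and is the same in both categories.

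Let $\mathcal G(\mu,V,\lambda)$ be the space of pairs of morphisms, one in $\mathcal O$ and one in $\mathcal M$, generated by the pairs $\iota_\omega$, $\iota_\omega^\vee$ and $u_\kappa$, $\kappa\in P_\tau$, under products and morphisms of $\mathcal C$. It suffices to prove that $\mathcal G$ projects bijectively to $\mathcal O$.

Let $\mathcal B(\mu,V,\lambda)\subset\mathcal G(\mu,V,\lambda)$ be spanned by the images of the $\iota^\vee_\Lambda\cdot\iota_{\Lambda+\nu}\cdot u_\kappa$. By contraction, these spans increase with $\Lambda$. Since $\dim\operatorname{Hom}(V_\Lambda^*\otimes V_{\Lambda+\nu},V)\le\dim V[\nu]$, the dimension of $\mathcal B$ is at most the right-hand side of (4.7). Clearly $\mathcal B\cdot\iota_\Lambda\subset\mathcal B$. By Lemma 7.1, for fixed $V$ and deep $\lambda$, the space $\mathcal B$ is the graph of the deep correspondence. So it is closed under products in that range.

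Define the *defect* of $(\mu,V,\lambda)$ as the maximum of $(h,\nu)$ over the weights of $V$, minus $(h,\mu-\lambda)$.

*Step 1.* For each $n$ there is $\Lambda_0$ with the following property. Let $\Lambda\in\Lambda_0+P^+$ and $\lambda\in\Omega$. Let $\mu$ be deep, with a bound depending only on $n$, and let the defect of $(\mu,V_\Lambda,\lambda)$ be at most $n$. Then
$$\mathcal B(\mu,V_\Lambda,\lambda)=\mathsf r\bigl(\mathcal B(\mu,V_{\Lambda_0},\lambda+\Lambda-\Lambda_0)\cdot\iota_{\Lambda-\Lambda_0}\bigr),\tag{10.1}$$
and this space projects bijectively to $\mathcal O$.

To see this, choose $\Lambda_0$ so that the weight multiplicities at depth at most $n$ have stabilized. By (4.7) and the bound on $\dim\mathcal B$, it is enough to show that $f\mapsto\mathsf r(f\cdot\iota)$ is injective in $\mathcal O$.

A nonzero singular vector of $V_\Lambda\otimes M(\lambda)$ has a nonzero coefficient at the $\Pi$-highest vector of $V_\Lambda$. This coefficient lies in $U^-\otimes\mathcal T_\tau$. Under Cartan products these coefficients multiply, up to a rescaling of the $\mathsf F_i$. The algebra $U^-\otimes\mathcal T_\tau$ is a domain, so injectivity follows.

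*Step 2.* Fix $V'$ and $n$. Suppose that all constituents of $V$ have highest weights in $\Lambda_0+P^+$, and that $(\mu,V,\lambda)$ has defect at most $n$. If $\mu$ is deep in terms of $V'$ and $n$ only, then
$$\mathcal B(\mu',V',\mu)\cdot\mathcal B(\mu,V,\lambda)\subset\mathcal B.$$
Indeed, (10.1) reduces this to a product in the deep range, followed by a factor $\iota$ on the right.

*Step 3.* For every $f\in\mathcal G$ and all large $\Lambda$, we have $\iota_\Lambda\cdot f\in\mathcal B$.

This is obvious for $f=\iota_\omega$ and $f=u_\kappa$. For $f=\iota_\omega^\vee$, the defect of $\iota_\Lambda\cdot f$ is a constant independent of $\Lambda$ and $N_0$. For one fixed large $\Lambda_1$, the product lies in the deep range if $N_0$ is large. Step 2, with $V'$ fundamental, then allows us to increase $\Lambda$ indefinitely. These finitely many requirements fix $N_0$.

Now let $f=f_1\cdot f_2$, with the assertion known for both factors. By (10.1), $\iota_\Lambda\cdot f_1$ is a sum of images of products $g\cdot\iota_{\Lambda'}$. Here $g\in\mathcal B$ involves a module independent of $\Lambda$, and $\Lambda'$ grows with $\Lambda$. The element $\iota_{\Lambda'}\cdot f_2$ lies in $\mathcal B$ and has bounded defect. For large $\Lambda$, Step 2 applies to $g\cdot(\iota_{\Lambda'}\cdot f_2)$.

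*Step 4.* Any morphism $f$ is a nonzero multiple of the contraction of $\iota^\vee_\Lambda\cdot\iota_\Lambda\cdot f$. If $f\in\mathcal G$ has zero projection to $\mathcal O$, then $\iota_\Lambda\cdot f=0$ by Steps 3 and 1, and so $f=0$. If $f$ is a morphism of $\mathcal O$, then $\iota_\Lambda\cdot f$ lifts to $\mathcal B$ for large $\Lambda$ by Step 1, and so $f$ lifts to $\mathcal G$. ∎

Let $\mathcal P\subset\mathcal O$ be the additive category generated by the summands of the $V\otimes M(\lambda)$, $\lambda\in\Omega$. Proposition 10.1 and duality in $\mathcal C$ give a module functor $\mathcal F:\mathcal P\to\mathcal M$ with $\mathcal F(M(\lambda))=X_\lambda$ for $\lambda\in\Omega$.

The objects of $\mathcal P$ are projective and have Verma flags. Their Verma multiplicities embed the split Grothendieck group of $\mathcal P$ in $\mathbb Z[P/P_\tau]$, by unitriangularity. The elements $e^\lambda\operatorname{ch}V$, $\lambda\in\Omega$, span $\mathbb Z[P/P_\tau]$. Therefore $\mathcal P$ contains every $\mathbb P(\mu)$, and
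$$[\mathcal F(\mathbb P(\mu))]=\sum_\nu[M(\nu):L(\mu)]\,A_H(e^\nu).\tag{10.2}$$

## 11. Quantum homogeneous spaces

**Theorem 11.1.** Let $H\subset G$ be a connected reductive subgroup, and let $q$ be not a root of unity. Up to equivalence of $\mathcal C$-module categories, the quantizations of $G/H$ are exactly the categories $\mathcal O^+(\mathfrak d)$, where $\mathfrak d$ is a datum adapted to $H$ for some choice of simple roots of $G$.

*Proof.* These categories are quantizations by Proposition 5.1. Conversely, let $\mathcal M$ be a quantization, and let $\mathfrak d$ be the datum of Proposition 9.2.

Fix a simple root $\gamma$ of $H$. Let $\lambda$ be dominant, far from the wall of $\gamma$, and much farther from the other walls. Put $\mu=s_\gamma\cdot\lambda$. The term $\nu=\mu$ contributes $-[\mathsf H_\lambda]$ to (10.2). The left-hand side is the class of an object, so this term must cancel. In particular, $\mu$ is not $\mathfrak d$-dominant.

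By Proposition 9.2, the inequality $n_O(\mu)\le0$ is possible only when $\alpha_O^\vee$ is proportional to $\gamma^\vee$. There is at most one such resonant orbit $O$, so there is exactly one. The only other term in (10.2) is $\nu=s_O\cdot\mu$. Hence $A_H(e^{s_O\cdot\mu})=[\mathsf H_\lambda]$. The other walls are far away, so $s_O\cdot\mu=\lambda$ in $P/P_0$.

This holds for a Zariski dense set of $\lambda$. Therefore $s_O=s_\gamma$ as affine maps, and $W_H\subset W_{\mathfrak d}$. By Proposition 9.2, the two groups are equal and have the same dominant chamber. So $\mathfrak d$ is adapted.

By Proposition 5.1, the coefficient of $[\mathsf H_\lambda]$ in (10.2) now counts the occurrences of $L(\mu)$ in the modules $L(\lambda+\kappa)$, $\kappa\in P_0/P_\tau$. Thus $\mathcal F$ kills $\mathbb P(\mu)$ for non-dominant $\mu$, and sends $\mathbb P(\lambda)=M(\lambda)$ to $X_\lambda$ for dominant $\lambda$.

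Consequently, $\mathcal F$ factors through the module functor that takes a projective to its largest quotient which is a sum of dominant simple modules. It commutes with the $u_\kappa$, so it extends to a module functor $\mathcal O^+(\mathfrak d)\to\mathcal M$. This functor is a bijection on simple objects, hence an equivalence. ∎

**Theorem 11.2.** The space $G/H$ has a quantization if and only if $H$ is equivalent to a twisted centralizer. In particular, existence does not depend on $q$.

*Proof.* Let $H$ be a twisted centralizer, with $\theta:e_i\mapsto\xi_ie_{\tau i}$ on $\mathfrak g_\Gamma$ and with positive roots induced from $\Pi$. Torsion points are dense in the set of $\xi$ with the given fixed algebra. So we may assume that the $\xi_i$ are roots of unity.

Put $\Pi_1=\Gamma$. Since $P_0\perp\beta_O$ and $\tau$ is an isometry, there is a rational skew form $\omega$ on $P_0$ with $\omega(\kappa,\alpha_i-\alpha_{\tau i})=(\kappa,\alpha_i+\alpha_{\tau i})$. The algebra $\mathcal T$ with commutator $q^\omega$ satisfies (4.1). Scale the $x_i$ so that $\chi(\gamma)=\xi^\gamma q^{2(\rho_H,\gamma)}$. By (4.6), this datum is adapted to $H$.

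Conversely, let $\mathfrak d$ be adapted to $H$, and let $\theta$ be as in (4.6). Since $P_\tau\subset P_0$ and $P_0\perp\beta_O$, the Lie algebra of $S$ is the sum of $\mathfrak t_\Gamma^\tau$ and a central subspace of $\mathfrak l_\Gamma$. We may therefore treat each $\tau$-orbit of components of $\Gamma$ separately.

The affine actions agree, so $\rho_{\mathfrak d}$ and $\rho_H$ agree on the span of the coroots of $H$. For a simple root $\gamma$ of $H$ we have $-\gamma=s_\gamma\cdot0=-n_O(0)\alpha_O$. Moreover, $\gamma^\vee=\alpha_O^\vee/n_O(0)$ lies in the coroot lattice of $G$. So $R_H=R_{\mathfrak d}$, except that in a reversed component $A_{2n}$ some roots $\varepsilon_i$ may be doubled.

*The non-exceptional case.* Pass to the Levi subalgebra of $\mathfrak g_\Gamma$ that centralizes the $W_H$-invariants in $\mathfrak t_\Gamma^\tau$. Let $\mathfrak k$ be the fixed algebra of $\theta$ in its derived algebra. Then $R_H$ has full rank in $R_{\mathfrak k}$, and it consists of the roots with $\langle\rho_H,\gamma^\vee\rangle\in\mathbb Z$.

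Thus $\exp(2\pi i\rho_H)$ is an automorphism of order at most two of the Langlands dual algebra $\mathfrak k^\vee$, with semisimple fixed subalgebra. Suppose it acts nontrivially on some simple ideal. Its $(-1)$-eigenspace there is an irreducible orthogonal module over the fixed subalgebra. But $\rho_H$ is the half-sum of the positive coroots of that subalgebra. So $\exp(2\pi i\rho_H)$ acts on this module by the Frobenius–Schur indicator, which is $+1$. This contradiction gives $R_H=R_{\mathfrak k}$.

*The exceptional case.* Here $R_H$ is a reduced subsystem of $BC_n$. After sign changes, the coordinates split into blocks of types $A$, $B$, $C$ and $D$.

There is at most one block of type $B$. Indeed, let $\varepsilon_i,\varepsilon_j\in R_H$. They lie in $R_{\mathfrak d}$, so $\varepsilon_i-\varepsilon_j$ is a root of $\mathfrak g_\Gamma^\theta$. The corresponding coordinates of $\rho_H$ both lie in $\frac12+\mathbb Z$. Hence $\varepsilon_i-\varepsilon_j\in R_H$, by (4.6).

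So $R_H$ is the root system of a block sum of algebras $\mathfrak{gl}_k$, $\mathfrak{sp}_{2k}$, $\mathfrak{so}_{2k}$ and at most one $\mathfrak{so}_{2k+1}$ in $\mathfrak{sl}_{2n+1}$. Here $\mathfrak{gl}_k$ acts on $\mathbb C^k\oplus(\mathbb C^k)^*$. This sum is a twisted centralizer in the Levi subalgebra with blocks of sizes $(k,k)$, $2k$ and $2k+1$. It remains one when embedded diagonally in the components permuted by $\tau$. ∎

**Corollary 11.3.** Let $q$ be not a root of unity.

1. Every closed conjugacy class and every symmetric space $G/G^\theta$ has a quantization, and all of its quantizations are realized on highest weight $\mathfrak d$-modules.
2. If $H\subset SL(N)$ is connected and irreducible, then $SL(N)/H$ has a quantization only for $H=SL(N)$, $SO(N)$ or $Sp(N)$.
3. The space $Spin(7)/G_2$ has no quantization.

*Proof.* In (1), the isotropy groups are connected [St] and are twisted centralizers.

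In (2), an equivalent twisted centralizer is also irreducible, so $\mathfrak l=\mathfrak g$. By Schur's lemma, every inner power of $\theta$ is trivial. Hence $\theta$ is the identity or an outer involution. The group $H$ has the same dimension and the same invariant bilinear forms as $G^\theta$, so it is one of the three groups listed.

In (3), no fixed subalgebra in a Levi subalgebra of type $B_3$ has type $G_2$. ∎
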